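\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qpb}{\bar{\Q}_p}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\tS}{\widetilde{\mathbf{S}}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\fe}{\mathfrak{e}}
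\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ts}{\widetilde{\mathfrak{s}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Capp}{Cap}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tr}{Tr}

\title{On pro-$p$ identities of $p$-adic Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how much of a compact $p$-adic Lie group is remembered by its pro-$p$ identities. For $p\geq 5$ we show that a semisimple group $H$ virtually satisfies the identities of a group $G$ exactly when each simple factor of $\Lie H\otimes\Qpb$ embeds in $\Lie G\otimes\Qpb$. In particular, the identities of a simple group determine its Dynkin diagram, and some identity of $d\times d$ matrices fails on every open subgroup of $\SL_{d+1}(\Z_p)$. We deduce this from a description of the hereditarily just infinite sections of $\GL_d(R)$, for an arbitrary commutative pro-$p$ ring $R$. We end with an application to the field cut out by all Galois representations of a given dimension.
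\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. A \emph{pro-$p$ identity} of a pro-$p$ group $G$ is an element of a free pro-$p$ group of finite rank which is killed by every continuous homomorphism to $G$. Such identities are infinite words, so a group may satisfy non-trivial ones and still contain abstract free subgroups. Zubkov \cite{Zub} found non-trivial identities for pro-$p$ groups of $2\times 2$ matrices when $p$ is odd, and Ben-Ezra--Zelmanov \cite{BZ} did so for $p=2$. Their existence in every dimension amounts to the conjecture, discussed by Lubotzky--Shalev \cite{LS}, that a non-abelian free pro-$p$ group is not linear over a commutative pro-$p$ ring. Barnea--Larsen \cite{BL} proved non-linearity over local fields, and Zelmanov \cite{Zel} announced the conjecture for $p$ large compared with the dimension.

For algebras, identities are known to do much more than exist. The Amitsur--Levitzki identity \cite{AL} separates $d\times d$ matrices from larger ones, and by a theorem of Razmyslov \cite{Raz} a finite-dimensional simple Lie algebra over an algebraically closed field is determined by its identities. This paper is about the corresponding question for groups.

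\medskip
\noindent\textbf{Problem.} Which semisimple $p$-adic Lie groups satisfy the pro-$p$ identities of a given $p$-adic Lie group? In particular, do pro-$p$ identities separate $\SL_d(\Z_p)$ from $\SL_{d+1}(\Z_p)$?
\medskip

One cannot simply exponentiate a Lie identity, since the exponential has unbounded denominators and need not lie in the free pro-$p$ group. Nor does non-linearity of free groups settle the problem, because an identity of $\SL_d(\Z_p)$ obtained in that way might hold in all dimensions. We solve the problem for $p\geq 5$.

\begin{thm}[see \S\ref{s:identities}]\label{A}
Assume $p\geq 5$. Let $G$ and $H$ be $p$-adic analytic pro-$p$ groups with Lie algebras $\fg$ and $\fh$, and assume that $\fh$ is semisimple. The following are equivalent.
\begin{enumerate}
\item Some open subgroup of $H$ satisfies all the pro-$p$ identities of $G$.
\item Every simple factor of $\fh\otimes\Qpb$ embeds in $\fg\otimes\Qpb$.
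\end{enumerate}
\end{thm}

Thus, if $\fg$ and $\fh$ are simple, each of $G$ and $H$ has an open subgroup satisfying the identities of the other if and only if their Dynkin diagrams over $\Qpb$ have the same connected components.

Theorem \ref{A} comes from a statement about linear groups over arbitrary pro-$p$ rings, for which we need some vocabulary.

\begin{defn}
A \emph{section} of a profinite group is a continuous quotient of a closed subgroup. An infinite pro-$p$ group is \emph{hereditarily just infinite} if every non-trivial closed normal subgroup of an open subgroup is open.
\end{defn}

\begin{thm}[see \S\ref{s:sections}]\label{B}
Assume $p\geq 5$. Let $\bL\subset\GL_d$ be a closed subgroup scheme over $\Z_p$ and $R$ a commutative pro-$p$ ring. Let $Q$ be a hereditarily just infinite pro-$p$ group which is not virtually abelian and is a section of $\bL(R)$.
\begin{enumerate}
\item There are a local field $k$ and an adjoint absolutely simple group $\bS$ over $k$, with $\dim\bS\leq d^2$, such that an open subgroup of $Q$ is isomorphic to a compact subgroup of $\bS(k)$. This subgroup contains the image of an open subgroup of $\tS(k)$, where $\tS$ is the simply connected cover of $\bS$.
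\item If $k$ has characteristic zero, then $p$ is not nilpotent in $R$ and $\Lie(\bL_{\Qpb})$ contains a simple subalgebra of the same type as $\bS$.
\end{enumerate}
\end{thm}

Here $R$ need not be Noetherian, and nothing is assumed about the subgroup of which $Q$ is a quotient. The heart of the proof is the behaviour of a family of representations along the divisors where its adjoint representation may become reducible; we outline it in \S\ref{sketch}.

\begin{rem}
We do not treat $p=2$ and $p=3$. The proof passes through groups of characteristic $p$, even for Theorem \ref{A}, and Lemma \ref{V} fails for some simple groups in characteristics $2$ and $3$.
\end{rem}

Write $\GL_d^1(R)$ for the kernel of reduction modulo the Jacobson radical $\rad R$, and similarly for $\SL_d$. We obtain a pro-$p$ counterpart of the Amitsur--Levitzki identity.

\begin{cor}[see \S\ref{s:identities}]\label{C}
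For $p\geq5$ and $d\geq 1$ there is a pro-$p$ word in two variables which is an identity of $\GL_d^1(R)$ for every commutative pro-$p$ ring $R$, and is not an identity of any open subgroup of $\SL^1_{d+1}(\Z_p)$.
\end{cor}

There is also a consequence for Galois representations. For a field $F$ with absolute Galois group $G_F$, let $F_d$ be the compositum of the extensions cut out by \emph{all} continuous representations $G_F\to\GL_d(R)$ over all finite commutative rings $R$.

\begin{cor}[see \S\ref{s:galois}]\label{D}
Let $p\geq 5$ and let $\rho:G_F\to\GL_n(\Q_p)$ be continuous. Every simple subalgebra of $\Lie\rho(G_F)$ whose type does not occur in $\mathfrak{gl}_d(\Qpb)$ is contained in $\Lie\rho(G_{F_d})$.

In particular, let $X/F$ be an abelian variety of dimension $g\geq 2$, with $F$ of characteristic zero, whose $p$-adic Galois image contains an open subgroup of $\mathrm{Sp}_{2g}(\Z_p)$. Then $X$ has only finitely many $p$-power torsion points over the field generated by the torsion points of all abelian varieties over $F$ of dimension less than $g$.
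\end{cor}

For a finite compositum this would follow at once from Lie theory. An infinite compositum also contains the fields cut out by all $p$-adic limits of its members, and the corollary says that nothing of larger type appears along with them.

\subsection{Sketch of the proof of Theorem \ref{B}}\label{sketch}
Let $\varphi$ be the map onto $Q$, and call a normal subgroup \emph{essential} if $\varphi$ does not kill it. Commutators of essential subgroups are essential. This lets us assume that $\varphi$ is defined on a Zariski dense subgroup $\Gamma$ of a simple group $\bS$ over the fraction field of a complete local domain $A$ generated by characteristic polynomials.

In \S\ref{s:trace} we show that the image of $\Z_p[[\Gamma]]$ in the non-trivial constituent of the adjoint representation contains $cM_n(A)$ for some non-zero $c\in A$, compatibly with the filtration by powers of the augmentation ideal. In \S\ref{s:newton} we use this to run an iteration, which starts from one element $\gamma\neq1$ congruent to $1$ modulo $c^8$ and produces a whole congruence subgroup in the closed normal subgroup generated by $\gamma$.

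Such an element need not be visible a priori, and we find it in \S\ref{s:sections} by an alternative. If $\varphi$ factors through the reduction of $\Gamma$ along some divisor, we replace $\Gamma$ by that reduction and use induction. If not, the kernels of all these reductions are essential, and their iterated commutators provide $\gamma$. A non-trivial kernel of $\varphi$ would then contain a congruence subgroup, which is essential. So $\varphi$ is injective, and this forces $A$ to have dimension one.

\subsection{Relation to earlier work}
Pink \cite{Pink98} determined the compact Zariski dense subgroups of simple groups over local fields. We borrow from him the representation $V$ of Lemma \ref{V} and the use of commutators lifted to $\tS$; descent to a field of traces goes back to Vinberg \cite{Vin}. Jaikin-Zapirain \cite{JZ} proved that a just infinite pro-$p$ group which is a \emph{subgroup} of $\GL_d(R)$ is linear over $\Z_p$ or $\F_p[[t]]$. For a \emph{quotient} of a subgroup one has first to relate closed normal subgroups to ideals, and this is where our work lies.

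Congruence subgroups in two-dimensional representations over rings of higher Krull dimension were constructed by Hida \cite{Hida}, Lang \cite{Lang}, Bella\"{\i}che \cite{Bel} and Conti--Lang--Medvedovsky \cite{CLM}, using Pink's Lie theory for $\SL_2$ \cite{Pink93}. Their big image theorems ask for a residually regular element, which is not available here since our residual representations are trivial. In its place we use the trace identities for Capelli polynomials, due to Razmyslov \cite{Raz} and Zubrilin \cite{Zubr}. The proof announced in \cite{Zel} also rests on the theory of polynomial identities.

\subsection*{Notation and conventions}
\begin{enumerate}
\item From now on $p\geq5$. Generation of profinite groups, commutator subgroups and derived series are understood topologically.
\item A \emph{coefficient domain} is a complete Noetherian local domain with finite residue field of characteristic $p$. Its integral closure in a finite extension of its fraction field is finite over it, and is again a coefficient domain.
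\item A finitely generated module over a coefficient domain carries the topology defined by the maximal ideal. It is compact, and its submodules are closed.
\item A \emph{simple group} means a connected adjoint absolutely simple algebraic group $\bS$. We put $\fs=\Lie\bS$ and $\ts=\Lie\tS$, and write $\kappa:\bS\times\bS\to\tS$ for the morphism lifting the commutator $(g,h)\mapsto ghg^{-1}h^{-1}$.
\item The \emph{type} of a simple group, or of a simple Lie algebra in characteristic zero, is the Dynkin diagram of any of its geometric simple factors. A type \emph{occurs} in a Lie algebra of characteristic zero if, over an algebraic closure, there is a simple subalgebra of that type. This is unaffected by field extension.
\end{enumerate}

\section{Some properties of representations over coefficient domains}
This section collects the facts on algebraic groups that we need. Let $B$ be a coefficient domain with fraction field $E$, and $P$ a pro-$p$ group.

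\subsection{Continuous representations}
\begin{defn}
A function $P\to E$ is \emph{continuous} if it is a continuous map to some finitely generated $B$-submodule of $E$. If $\bM$ is a linear algebraic group over $E$, a homomorphism $\rho:P\to\bM(E)$ is \emph{continuous over $B$} if $f\circ\rho$ is continuous for every regular function $f$ on $\bM$.
\end{defn}

For $\bM\subset\GL_n$ it suffices to test the matrix entries. Continuity is preserved by finite extensions of $E$ and by morphisms of algebraic groups, and the inverse image under $\rho$ of a Zariski closed set is closed. In every representation of $\bM$ the group $P$ preserves a finitely generated $B$-submodule of full rank, so its action extends to $\Z_p[[P]]$.

\subsection{The adjoint representation}
\begin{lemma}\label{V}
Let $\bS$ be a simple group over a field of characteristic $0$ or $p$, and let $V$ be the image of $\ts\to\fs$.
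\begin{enumerate}
\item $V$ is absolutely irreducible and $\bS\to\GL(V)$ is a closed immersion.
\item $\bS$ acts trivially on the kernel of $\ts\to V$.
\item $\fs$ has no non-zero invariants and $\ts$ has no non-zero coinvariants.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Hog} (see also \cite[\S1]{Pink98}), for $p\geq5$ the Lie algebra $V$ is absolutely simple, and $\ts=V=\fs$ unless the characteristic is $p$ and $\bS$ has type $A_{m-1}$ with $p\mid m$. In that case the three modules are geometrically $\mathfrak{sl}_m$, $\mathfrak{psl}_m$ and $\mathfrak{pgl}_m$, with $m\geq5$. Then $\mathfrak{sl}_m$ is perfect and $\mathfrak{pgl}_m$ acts faithfully on $\mathfrak{psl}_m$. In all cases $\bS\to\GL(V)$ is injective on geometric points and on Lie algebras, and the assertions follow.
\end{proof}

\subsection{Reduction along a divisor}
\begin{lemma}\label{reduction}
Assume that $B$ is normal. Let $\bS$ be a simple group over $E$, let $\psi:P\to\bS(E)$ be continuous, and let $\gq$ be a height one prime of $B$, with valuation $v_\gq$. Let $\cS$ be the adjoint Chevalley group over $\Z$ of the same type as $\bS$.
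\begin{enumerate}
\item There are a finite extension $E'/E$, a prime $\gq'$ above $\gq$ in the integral closure $B'$ of $B$ in $E'$, and an isomorphism $\bS_{E'}\simeq\cS_{E'}$ under which $\psi(P)\subset\cS(B'_{\gq'})$.
\item The reduction $\psi_\gq$ of $\psi$ modulo $\gq'$ is continuous over $B'/\gq'$.
\item Let $N_j$ be the $j$-th derived subgroup of $\ker\psi_\gq$, and $f$ a regular function on $\bS$ with $f(1)=0$. Then $\inf_{g\in N_j} v_\gq(f(\psi(g)))\to\infty$ as $j\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is the argument of \cite[Prop.~8]{Serre}. After a finite extension $\bS$ is split. The group $\psi(P)$ is bounded for the chosen discrete valuation, so it fixes a point of the Bruhat--Tits building, and hence the barycentre of a facet. After conjugation this is a rational point of the standard apartment. After adjoining a suitable root of a uniformizer it is a translate of the origin by an element of the split torus, and the stabilizer of the origin is $\cS(B'_{\gq'})$.

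(ii) In a faithful representation of $\cS$ the entries of $\psi$ are continuous with values in a finitely generated $B'$-submodule of $B'_{\gq'}$. Reduction is $B'$-linear on this submodule, hence continuous.

(iii) In the same representation, congruence to $1$ modulo $\gq'^aB'_{\gq'}$ is a closed condition on $P$. The commutator of two matrices satisfying it is congruent to $1$ modulo $\gq'^{2a}B'_{\gq'}$.
\end{proof}

\section{The ring of traces and the image of the completed group ring}\label{s:trace}

In this section and the next, $B$ is a normal coefficient domain with fraction field $E$, and $\bS$ is a simple group over $E$. We are given a finitely generated pro-$p$ group $\Gamma$ with a continuous Zariski dense embedding $\Gamma\subset\bS(E)$. Put $n=\dim V$, and let $\cA$ be the image of $\Z_p[[\Gamma]]$ in $\End_E V$. By Lemma \ref{V} and Burnside's theorem, $\cA$ spans $\End_EV$.

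\subsection{Descent}
The group $\Gamma\times\Gamma$ acts on $\End_EV$ by $x\mapsto gxh^{-1}$. As it preserves a lattice and $B$ is normal, the elements of $\Z_p[\Gamma\times\Gamma]$ have characteristic polynomials with coefficients in $B$.

\begin{defn}\label{defA}
The \emph{ring of traces} $A=A(\Gamma)$ is the closed subring of $B$ generated by these coefficients. We write $K$ for its fraction field. We fix $z_0\in\cA$ with $\Tr z_0\neq0$ and put $\tau(z)=\Tr(z)\Tr(z_0)$ for $z\in\End_EV$.
\end{defn}

Since $\tau(z)$ is the trace of $x\mapsto zxz_0$, we have $\tau(\cA)\subset A$.

\begin{lemma}\label{descent}
The ring $A$ is a coefficient domain. The group $\bS$ has a form over $K$ such that $\Gamma\subset\bS(K)$, and this embedding is continuous over $A$.
\end{lemma}

\begin{proof}
The action of $\Gamma\times\Gamma$ defines a continuous determinant in the sense of Chenevier. It is residually the determinant of a trivial representation, because the group is pro-$p$. As the group is finitely generated, the corresponding universal deformation ring is Noetherian, and it is topologically generated by coefficients of characteristic polynomials \cite[Cor.~1.14, Props.~3.3 and 3.7]{Che}. So $A$ is a quotient of it.

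Choose $e_1,\dots,e_{n^2}\in\cA$ forming a basis of $\End_EV$. The form $\tau(xy)$ is non-degenerate and its Gram matrix in this basis has entries in $A$. Hence
\begin{equation}\label{coords}
\text{the coordinates of $z\in\cA$ are fixed $K$-linear combinations of the $\tau(ze_i)$.}
\end{equation}
Thus $K\cA$ is a $K$-form of the algebra $\End_EV$, and the coordinates are continuous over $A$ on $\Gamma$. The Zariski closure of $\Gamma$ in the unit group of $K\cA$ is a $K$-form of the image of $\bS$ in $\GL(V)$, which is $\bS$ by Lemma \ref{V}(i).
\end{proof}

From now on $\bS$, $\tS$ and $V$ are taken over $K$, so that $K\cA=\End_KV$. We write $\gm$ for the maximal ideal of $A$ and fix a basis of $V$.

\subsection{Comparison of two filtrations}
Let $I^m\subset\Z_p[[\Gamma]]$ be the closure of the $m$-th power of the augmentation ideal of $\Z[\Gamma]$, with $I^0=\Z_p[[\Gamma]]$, and let $\cA_m$ be its image in $\cA$. Let $F^m$ be the ideal of $A$ generated by the products
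\[
\tau(z_1)\cdots\tau(z_j),\qquad j\geq0,\quad z_i\in\cA_{a_i},\quad a_1+\dots+a_j\geq m.
\]
Then $F^0=A$ and $F^aF^b\subset F^{a+b}$. We have $F^1\neq0$ because $\cA_1$ spans $\End_KV$. Since $\Gamma$ is pro-$p$, we have $\tau(\cA_1)\subset\gm$ and $\cA_a\to0$. A generator of $F^m$ with $m$ large has either one large $a_i$ or many positive ones, so $F^m\to0$.

\begin{prop}\label{filtrations}\
\begin{enumerate}
\item Let $f$ be a regular function on $\bS$, extended linearly and continuously to $\Z_p[[\Gamma]]$. There is a non-zero $c\in A$ with $cf(I^m)\subset F^m$ for all $m\geq0$.
\item There is a non-zero $c\in A$ with $cF^mM_n(A)\subset\cA_m$ for all $m\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) This is clear for constants, and holds for matrix coefficients of $V$ by \eqref{coords}. These generate the coordinate ring, since $\bS$ is closed in $\SL(V)$. The coproduct sends $g-1$ to $(g-1)\otimes g+1\otimes(g-1)$. Hence $(f_1f_2)(I^m)$ lies in the closure of $\sum_a f_1(I^a)f_2(I^{m-a})$, and the property passes to products.

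(ii) Put $t=n^2$ and consider the Capelli polynomial
\[
\Capp(x_1,\dots,x_t;y)=\sum_{\sigma\in \mathfrak{S}_t}\mathrm{sgn}(\sigma)\,y_0x_{\sigma(1)}y_1\cdots x_{\sigma(t)}y_t .
\]
It is not identically zero on $M_n(K)$. Indeed, take the matrix units for the $x_i$, and for the $y_i$ matrix units linking each $x_i$ to the next; then only one term survives. By multilinearity it is non-zero on $\cA$.

Let $C_m\subset\cA_m$ be the closed additive subgroup generated by its values with $y_i\in\cA$, $x_i\in\cA_{a_i}$ and $\sum a_i\geq m$. As $\Capp$ is alternating in $t=\dim\End V$ variables, every linear operator $T$ on $\End V$ satisfies
\[
\Capp((1+sT)x_1,\dots,(1+sT)x_t;y)=\det(1+sT)\Capp(x_1,\dots,x_t;y),
\]
where $s$ is an indeterminate. Take first $T\in\Z_p[\Gamma\times\Gamma]$. It preserves each $\cA_a$, so comparing coefficients of $s^j$ gives $AC_m\subset C_m$. Take next $Tx=zxz_0$ with $z\in\cA_a$. Comparing coefficients of $s$ gives $\tau(z)C_m\subset C_{m+a}$. Therefore $F^mC_0\subset C_m\subset \cA_m$.

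Finally, $C_0$ is an $A$-module and a non-zero two-sided ideal of $\cA$. So $KC_0=M_n(K)$, and $C_0\supset cM_n(A)$ for some $c\neq0$.
\end{proof}

\section{Congruence subgroups contained in closed normal subgroups}\label{s:newton}

Choose a faithful representation of $\tS$ over $K$, and let $\cE$ be the linear span of $\tS$ in the matrix algebra. It is a $K$-algebra containing $\ts$ and containing $\tS$ as a closed subvariety. The centre of $\tS$ acts trivially on $\cE$ by conjugation, so $\bS$ acts on $\cE$ by algebra automorphisms.

Fix a $\Gamma$-stable $A$-subalgebra $\cO\subset\cE$ which is finite over $A$ and spans $\cE$. One can take $A+bL$, where $L$ is a $\Gamma$-stable lattice and $b\neq0$ satisfies $bL\cdot L\subset L$. Put $\Lambda=\ts\cap\cO$. For an ideal $J\subset\gm$,
\[
U(J)=\tS(K)\cap(1+J\cO)
\]
is a compact $\Gamma$-stable group. For $y$ in $V$ or in $\End V$, we write $\langle y\rangle$ for the fractional ideal generated by the coordinates of $y$.

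\begin{thm}\label{congruence}
There is a non-zero $c\in A$ with the following property. If a closed normal subgroup $N$ of $\Gamma$ contains an element $\gamma\neq1$ with $\langle\gamma-1\rangle\subset c^8A$, then $N$ contains the image of $U(J)$ for some non-zero ideal $J$.
\end{thm}

By Lemma \ref{V} and Zariski density we may fix $g_1,\dots,g_r\in\Gamma$ such that the map $\fs\to\fs^r$, $\nu\mapsto((g_i-1)\nu)_i$, is injective and the map $\ts^{\,r}\to\ts$, $(\nu_i)\mapsto\sum(g_i-1)\nu_i$, is surjective. The second map factors through $V^r$. We denote by $\bar\nu\in V$ the image of $\nu\in\ts$.

\begin{lemma}\label{constant}
There is a non-zero $c\in F^1$ such that, for all $m\geq 0$:
\begin{enumerate}
\item $cI^m\cO\subset F^m\cO$;
\item $c(u-1)\in J\Lambda+J^2\cO$ for every ideal $J\subset\gm$ and every $u\in U(J)$;
\item $I^m\nu\supset cF^m\langle\bar\nu\rangle\Lambda$ for every $\nu\in\ts$;
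\item if $\gamma\in\Gamma$ satisfies $\langle\gamma-1\rangle\subset c^2A$, and $\fe=c^{-1}\langle\gamma-1\rangle$, then the elements $u_i=\kappa(g_i,\gamma)$ lie in $U(\fe)$, and there are $\nu_i\in\ts$ with
\[
u_i-1\in\nu_i+\fe^2\cO,\qquad c^2\fe\subset\textstyle\sum_i\langle\bar\nu_i\rangle .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each property persists when $c$ is replaced by a non-zero multiple, and $F^1\neq0$. So we may treat them separately.

(i) Apply Proposition \ref{filtrations}(i) to the matrix coefficients of $\cE$.

(ii) Choose a $K$-linear projection $\pi:\cE\to\ts$. A linear form vanishing on $\ts$ is the linear part at $1$ of an equation of $\tS$. Hence on $\tS$ the function $(1-\pi)(u-1)$ is given by polynomials in $u-1$ without constant or linear terms. It suffices that $c$ clear the denominators of $\pi$ and of these polynomials.

(iii) By Proposition \ref{filtrations}(ii), $I^m\bar\nu\supset c_1F^m\langle\bar\nu\rangle A^n$ for a fixed $c_1\neq0$. Apply the surjection $V^r\to\ts$ above, under which the image of $(A^n)^r$ contains $c_2\Lambda$ for a fixed $c_2\neq0$. Since $(g_i-1)I^m\subset I^m$, we can take $c=c_1c_2$.

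(iv) Put $\fe_0=\langle\gamma-1\rangle$ and assume $\fe_0\subset A$. Arguing as in (ii) for $\bS\subset\End V$, we write $\gamma-1=\nu+\eta$ with $\nu\in\fs$, $c_1\langle\nu\rangle\subset\fe_0$ and $c_1\langle\eta\rangle\subset\fe_0^2$, where $c_1\neq 0$ does not depend on $\gamma$. If $\fe_0\subset c_1\gm$, then $\fe_0\subset\langle\nu\rangle+\gm\fe_0$, and Nakayama's lemma gives $\fe_0\subset\langle\nu\rangle$.

The morphism $\kappa(g_i,\cdot)$ is the restriction of a polynomial map $\End V\to\cE$ sending $1$ to $1$. Let $\nu_i\in\ts$ be the value of its differential at $\nu$. Taylor expansion gives a fixed $c_2\neq0$ with
\[
c_2(u_i-1)\in\fe_0\cO,\qquad c_2(u_i-1-\nu_i)\in\fe_0^2\cO .
\]
Moreover $\bar\nu_i=(g_i-1)\nu$, so our choice of the $g_i$ gives $c_3\langle\nu\rangle\subset\sum\langle\bar\nu_i\rangle$ for a fixed $c_3\neq0$. Any non-zero $c\in c_1c_2c_3\gm$ will do.
\end{proof}

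The next lemma realizes the linear action of the group ring by products of conjugates. It matters that the power of $c$ in the error term does not depend on $m$.

\begin{lemma}\label{realize}
Let $\fe\subset cA$ be an ideal and $\widetilde N$ a closed $\Gamma$-stable subgroup of $U(\fe)$. For $u_1,\dots,u_r\in\widetilde N$ and $x_1,\dots,x_r\in I^m$ there is $u\in\widetilde N$ with
\[
u-1\in\textstyle\sum_i x_i(u_i-1)+c^{-2}\fe^2F^m\cO .
\]
\end{lemma}

\begin{proof}
Let $Y_a$ be the $A$-module $\fe I^a\cO$, and let $\cJ_m\subset\cO$ be the sum of the products $Y_{a_1}\cdots Y_{a_j}$ with $j\geq2$ and $\sum a_i\geq m$. By Lemma \ref{constant}(i), $Y_a\subset c^{-1}\fe F^a\cO$. As $c^{-1}\fe\subset A$, we get $\cJ_m\subset c^{-2}\fe^2F^m\cO$. The formula
\[
(g-1)(y_1\cdots y_j)=\sum_i g(y_1)\cdots g(y_{i-1})\cdot (g-1)(y_i)\cdot y_{i+1}\cdots y_j
\]
shows that $(g-1)\cJ_m\subset\cJ_{m+1}$ for $g\in\Gamma$.

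Let $Z_m$ be the set of $y\in Y_m$ such that $1+y+\cJ_m$ meets $\widetilde N$. It is closed by compactness. It is an additive subgroup, because $(Y_m+\cJ_m)\fe\cO\subset\cJ_m$. Suppose that $u=1+y+e\in\widetilde N$ with $y\in Y_m$ and $e\in\cJ_m$. Since $u^{-1}\in1+\fe\cO$,
\[
g(u)u^{-1}=1+\big((g-1)y+(g-1)e\big)u^{-1}\in1+(g-1)y+\cJ_{m+1}.
\]
Hence $(g-1)Z_m\subset Z_{m+1}$. As $Z_0$ contains $g(u_i-1)$ for every $g\in\Gamma$, it follows that $I^m(u_i-1)\subset Z_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{congruence}]
Take $c$, $\fe$, $u_i$ and $\nu_i$ as in Lemma \ref{constant}, so that $0\neq\fe\subset c^7A$. Let $\widetilde N\subset U(\fe)$ be the closed subgroup generated by the $\Gamma$-conjugates of the $u_i$. Its image in $\bS(K)$ lies in $N$, because $N$ is compact and normal, and the matrix entries of $\tS\to\bS$ are continuous on $U(\fe)$.

Put $J_m=c^4\fe F^m$ and let $w\in U(J_m)$. By Lemma \ref{constant}(ii),
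\[
w-1\in c^3\fe F^m\Lambda+\fe^2F^m\cO .
\]
By (iii) and (iv) of the same lemma, every element of $c^3\fe F^m\Lambda$ has the form $\sum x_i\nu_i$ with $x_i\in I^m$. By (i) and (iv),
\[
x_i(u_i-1)\in x_i\nu_i+c^{-1}\fe^2F^m\cO .
\]
Lemma \ref{realize} therefore gives $u\in\widetilde N$ with
\[
w-u\in c^{-2}\fe^2F^m\cO\subset c^5\fe F^m\cO\subset J_{m+1}\cO,
\]
where the last inclusion uses $c\in F^1$. Thus $wu^{-1}\in U(J_{m+1})$. By induction $U(J_0)\subset U(J_m)\widetilde N$ for all $m$. Since $F^m\to0$ and $\widetilde N$ is closed, $U(J_0)\subset\widetilde N$.
\end{proof}

\section{Hereditarily just infinite sections of linear groups}\label{s:sections}

Let $Q$ be a hereditarily just infinite pro-$p$ group which is not virtually abelian. Let $P$ be a finitely generated pro-$p$ group and $\varphi:P\to Q$ a continuous homomorphism with open image.

\subsection{Essential subgroups}
A closed normal subgroup $N$ of $P$ is \emph{essential} if $\varphi(N)\neq1$; then $\varphi(N)$ is open. As $Q$ has no open abelian subgroup, the commutator of two essential subgroups is essential. Consequently, finite intersections of essential subgroups are essential, and solvable subgroups are not. We shall freely replace $P$ by an open subgroup, or by its quotient by an inessential subgroup.

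\begin{lemma}\label{simple}
Let $\rho$ be a continuous representation of $P$ over a coefficient domain, with inessential kernel, and let $\bM$ be the Zariski closure of its image. After a finite extension of scalars, $\bM^\circ$ has a simple quotient $\bS$ such that the induced homomorphism from the open subgroup $\rho^{-1}(\bM^\circ)$ to $\bS$ has inessential kernel.
\end{lemma}

\begin{proof}
We may assume that $\rho$ is injective and $\bM$ connected. After a finite extension, $\bM$ maps with solvable kernel onto a product of simple groups $\bS_i$. The intersection of the kernels of the maps $P\to\bS_i$ is solvable, hence inessential. So the product is not empty, and one of these kernels is inessential.
\end{proof}

\subsection{The case where no reduction suffices}
\begin{prop}\label{terminal}
Suppose that $P=\Gamma\subset\bS(K)$ is as in \S\ref{s:trace}, with ring of traces $A$. Let $\bar A$ be the normalization of $A$ and $\psi$ the inclusion. Assume that for every height one prime $\gq$ of $\bar A$ the reduction $\psi_\gq$ of Lemma \ref{reduction} has essential kernel. Then $\varphi$ is injective, $K$ is a local field, and $\Gamma$ contains the image of an open subgroup of $\tS(K)$.
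\end{prop}

\begin{proof}
We first claim that for every non-zero $b\in A$ there is an essential subgroup $\Gamma_b$ all of whose elements satisfy $\langle\gamma-1\rangle\subset bA$. Choose non-zero $\delta,f\in A$ with $\delta\Gamma\subset M_n(A)$ and $f\bar A\subset A$. As $\bar A$ is normal, it is enough that the entries of $\gamma-1$ have valuation at least $v_\gq(bf)$ at every height one prime $\gq$. This is automatic unless $\delta bf\in\gq$. For each of the finitely many remaining primes it holds on a derived subgroup of $\ker\psi_\gq$, by Lemma \ref{reduction}(iii). We take for $\Gamma_b$ the intersection of these essential subgroups.

Let $N\neq1$ be a closed normal subgroup of $\Gamma$, and $c$ as in Theorem \ref{congruence}. Since $\bS$ is simple and adjoint, both $N$ and $\Gamma_{c^8}$ are Zariski dense. So they do not commute, and $N\cap\Gamma_{c^8}\neq1$. By Theorem \ref{congruence}, $N$ contains the image of some $U(J)$ with $J\neq0$. The morphism $\kappa$ is polynomial and $\kappa(1,1)=1$, hence $\kappa(\Gamma_b,\Gamma_b)\subset U(J)$ for a suitable $b\neq0$. Thus $N$ contains $[\Gamma_b,\Gamma_b]$ and is essential. This proves that $\ker\varphi=1$. Taking $N=\Gamma$, we also see that $\Gamma$ contains the image of some $U(J)$ with $J\neq0$.

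It remains to show that $\dim A=1$; the group $U(J)$ is then open in $\tS(K)$. The dimension is positive since $\Gamma$ is infinite. As $\varphi$ is injective, every $\ker\psi_\gq$ is open. Each open subgroup of $\Gamma$ is Zariski dense, so it contains an element $\gamma$ with $\Tr\gamma\neq n$. If $\gamma\in\ker\psi_\gq$, then all its eigenvalues reduce to $1$, so $\Tr\gamma-n\in\gq$. Therefore a given open subgroup equals $\ker\psi_\gq$ for only finitely many $\gq$. Since $\Gamma$ has countably many open subgroups, $\bar A$ has countably many height one primes.

These primes cover the maximal ideal of $\bar A$, by Krull's principal ideal theorem. If $\dim\bar A\geq2$, each is a closed subgroup of infinite index, which contradicts Baire's theorem.
\end{proof}

\subsection{Induction on the Zariski closure}
\begin{prop}\label{induction}
Let $\rho$ be a continuous representation of $P$ over a coefficient domain $B$, with inessential kernel and Zariski closure $\bM$. There are a local field $k$, a simple group $\bS_0$ over $k$ with $\dim\bS_0\leq\dim\bM$, and an isomorphism of an open subgroup of $Q$ with a compact subgroup of $\bS_0(k)$ containing the image of an open subgroup of $\tS_0(k)$. If $k$ has characteristic zero, then so does $B$, and the type of $\bS_0$ occurs in $\Lie\bM$.
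\end{prop}

\begin{proof}
By Lemma \ref{simple}, and Levi's theorem for the last assertion, it suffices to treat a Zariski dense subgroup $P=\Gamma$ of a simple group $\bS$. By Lemma \ref{descent} we may work over the normalization $\bar A$ of $A=A(\Gamma)$. Put $e=1$ if $A$ has characteristic zero and $e=0$ otherwise. We use induction on
\[
(\dim\bS,\ e,\ \dim A)
\]
in the lexicographic order.

If every $\ker\psi_\gq$ is essential, Proposition \ref{terminal} gives the result with $k=K$ and $\bS_0=\bS$. Otherwise choose $\gq$ such that $\ker\psi_\gq$ is inessential. The homomorphism $\psi_\gq$ is continuous over $B'/\gq'$, with values in the Chevalley group $\cS$ of the same type as $\bS$. We distinguish three cases.
\begin{enumerate}
\item Its image is not Zariski dense. Then Lemma \ref{simple} leads to a simple group of smaller dimension.
\item Its image is Zariski dense and the characteristic has changed. Then $e$ drops.
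\item Its image is Zariski dense and the characteristic is unchanged. The representation $V$ of $\cS$ is defined over the prime field, so the characteristic polynomials of Definition \ref{defA} commute with reduction. The ring of traces of $\psi_\gq(\Gamma)$ is then $A/(A\cap\gq)$, which has smaller dimension.
\end{enumerate}
In each case the induction hypothesis gives the proposition for $\psi_\gq$. Its Zariski closure is contained in a fibre of $\cS$, so $\dim\bS_0\leq\dim\bS$. If $k$ has characteristic zero, then so do $B'/\gq'$ and $A$, and the type of $\bS_0$ occurs in $\Lie\cS_\Q$, hence in $\fs$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The Frattini subgroup of $Q$ is non-trivial, hence open, so $Q$ is finitely generated. Passing to a Sylow subgroup and lifting generators, we find a finitely generated pro-$p$ group $P\subset\bL(R)$ mapping onto $Q$.

The ring $R/\rad R$ is a product of finite fields of characteristic $p$. The image of $P$ in $\GL_d(R/\rad R)$ is therefore nilpotent of finite exponent, and hence finite. Replacing $P$ by an open subgroup, we may assume that it is generated by $g_1,\dots,g_s\in\GL_d^1(R)$. The entries of the $g_i-1$ define a continuous homomorphism from a power series ring over $\Z_p$ to $R$. Its image $R_0$ is a complete Noetherian local ring, and $P\subset\bL(R_0)$.

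The kernels of the reductions of $P$ modulo the finitely many minimal primes of $R_0$ have nilpotent intersection. One of them is thus inessential, and we apply Proposition \ref{induction} to the corresponding reduction. Its Zariski closure lies in a fibre of $\bL$, and has characteristic $p$ if $p$ is nilpotent in $R$. This gives both assertions.
\end{proof}

\section{Applications to identities and to Galois representations}

Let $\fh_0$ be a simple Lie algebra over $\Q_p$, and $Q$ an open pro-$p$ subgroup of $\Aut(\fh_0)$. A closed normal subgroup of an open subgroup of $Q$ has Lie algebra $\fh_0$ or $0$. In the second case it is finite, hence centralized by an open subgroup, and so acts trivially on $\fh_0$. Thus $Q$ is hereditarily just infinite and not virtually abelian. Any compact $p$-adic Lie group whose Lie algebra contains $\fh_0$ has such a $Q$ as a section.

\begin{cor}\label{padic}
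Let $\bL$ and $R$ be as in Theorem \ref{B}, and let $H$ be a $p$-adic Lie group which is a section of $\bL(R)$. If $\fh_0$ is a simple subalgebra of $\Lie H$, then its type occurs in $\Lie(\bL_{\Q_p})$, and $p$ is not nilpotent in $R$.
\end{cor}

\begin{proof}
Apply Theorem \ref{B} to a group $Q$ as above. Suppose that $k$ has characteristic $p$. Then every open subgroup of $\tS(k)$ has elementary abelian sections of unbounded order, namely the quotients of congruence subgroups of levels $j$ and $2j$. This is impossible because $Q$ has finite rank \cite[Ch.~8]{DDMS}. So $k$ has characteristic zero, and $\fh_0\simeq\fs$ as Lie algebras over $\Q_p$. We conclude by Theorem \ref{B}(ii).
\end{proof}

\subsection{Separation by identities}\label{s:identities}

\begin{proof}[Proof of Theorem \ref{A}]
Assume (i), and replace $H$ by the open subgroup in question. It is a quotient of a free pro-$p$ group $\Phi$ of some finite rank $s$. Let $X=G^s$. The kernel of the evaluation map $\Phi\to G^X$ consists of identities of $G$, so $H$ is a quotient of its image $P$.

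By Ado's theorem $G$ has an open normal subgroup $G_0$ which embeds in some $\GL_d(\Z_p)$. Let $\bL$ be its schematic closure. Since $P$ has only finitely many continuous homomorphisms to $G/G_0$, the subgroup $P\cap G_0^X$ is open in $P$. Hence an open subgroup of $H$ is a section of $\bL(\Z_p^X)$. By Corollary \ref{padic}, every simple factor of $\fh\otimes\Qpb$ embeds in $\Lie(\bL_{\Qpb})$, necessarily inside the derived algebra. Now $\Lie(\bL_{\Q_p})$ is the algebraic hull of $\fg$, whose derived algebra is $[\fg,\fg]$ by \cite[Cor.~7.9]{Bor}. This proves (ii).

Assume (ii). Choose an open subgroup $\exp(L)$ of $G$, where $L\subset\fg$ is a lattice with $[L,L]\subset pL$. For a large enough finite extension $k/\Q_p$ and some $j$, the Lie algebra $\fh$ embeds in $(\fg\otimes k)^j$. An open subgroup of $H$ then embeds in $\exp(L\otimes\cO_k)^j$, where $\cO_k$ is the ring of integers of $k$. This group satisfies all the identities of $\exp(L)$ by Lemma \ref{analytic}, which proves (i).
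\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $R_0$ be the power series ring over $\Z_p$ in the entries of two $d\times d$ matrices $X,Y$. Let $W$ be the kernel of the homomorphism from the free pro-$p$ group of rank two to $\GL_d(R_0)$ given by $1+X$ and $1+Y$. By specialization, every element of $W$ is an identity of every $\GL_d^1(R)$.

The Lie algebra $\mathfrak{sl}_{d+1}(\Q_p)$ is generated by two elements, so there are $h_1,h_2\in\SL^1_{d+1}(\Z_p)$ generating an open subgroup $H$. If $w(h_1,h_2)=1$ for all $w\in W$, then $H$ is a section of $\GL_d(R_0)$, contrary to Corollary \ref{padic}. So some $w\in W$ is not an identity of $\SL^1_{d+1}(\Z_p)=\exp(p\,\mathfrak{sl}_{d+1}(\Z_p))$. By Lemma \ref{analytic} it is not an identity of any open subgroup.
\end{proof}

\subsection{The field cut out by $d$-dimensional representations}\label{s:galois}

\begin{proof}[Proof of Corollary \ref{D}]
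The group $\Gal(F_d/F)$ is a closed subgroup of $\GL_d(R_p)\times\GL_d(R')$, where $R_p$ is a product of finite rings of $p$-power order and $R'$ a product of finite rings of order prime to $p$. Let $\fh_0\subset\Lie\rho(G_F)$ be a simple subalgebra not contained in the ideal $\Lie\rho(G_{F_d})$. It embeds in the Lie algebra of $\rho(G_F)/\rho(G_{F_d})$. Hence some pro-$p$ subgroup $P\subset\Gal(F_d/F)$ maps onto an open subgroup $Q$ of $\Aut(\fh_0)$.

The kernel of $P\to\GL_d(R_p)$ is a pro-$p$ subgroup of $\GL_d(R')$, so it embeds in $\GL_d(R'/\rad R')$. A finite $p$-subgroup of $\GL_d$ over any field has derived length bounded in terms of $d$. This kernel is therefore solvable, and its image in $Q$ is trivial. Thus $Q$ is a section of $\GL_d(R_p)$, and the type of $\fh_0$ occurs in $\mathfrak{gl}_d(\Qpb)$ by Corollary \ref{padic}.

For the last assertion take $d=2g-2$. The field in question is contained in $F_d$, and $\mathfrak{sp}_{2g}$ has no faithful representation of dimension $d$. So the Lie algebra of the image of $G_{F_d}$ on the rational Tate module $V_pX$ contains $\mathfrak{sp}_{2g}$. Hence $V_pX$ has no non-zero $G_{F_d}$-invariants, and $X(F_d)[p^\infty]$ is finite.
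\end{proof}

\appendix

\section{Some facts about pro-$p$ word maps}

Let $L$ be a Lie algebra which is finite free over $\Z_p$, with $[L,L]\subset pL$. For every $p$-adically complete torsion-free commutative $\Z_p$-algebra $S$, the Campbell--Hausdorff series converges on $L\otimes S$ and defines a group $\exp(L\otimes S)$, functorially in $S$ (see \cite[\S9.4]{DDMS} for the estimates).

\begin{lemma}\label{analytic}
A pro-$p$ identity of an open subgroup of $\exp(L)$ is an identity of $\exp(L\otimes\cO_k)$ for every finite extension $k/\Q_p$.
\end{lemma}

\begin{proof}
Let $w$ be such an identity, in $s$ variables. Let $S$ be the $p$-adic completion of the ring of polynomial functions on $L^s$, and $\xi_1,\dots,\xi_s\in\exp(L\otimes S)$ the tautological elements. Modulo each power of $p$, the group $\exp(L\otimes S)$ is nilpotent of finite $p$-power exponent, so the $\xi_i$ generate a finite $p$-group. Hence $w(\xi_1,\dots,\xi_s)$ is a well-defined element of $L\otimes S$, whose specializations give the values of $w$ on $\exp(L\otimes\cO_k)$. Its coordinates are convergent power series vanishing on a neighbourhood of $0$ in $L^s$, so they are zero.
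\end{proof}

\end{document}
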